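\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbE}{\mathbb{E}}
\newcommand{\bbL}{\mathbb{L}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\lra}{\leftrightarrow}
\newcommand{\sq}{\square}

\title{\bf The phase diagram of the random-cluster model\\
on arbitrary isoradial graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The isoradial weights of the random-cluster model are shown to be critical for
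every $q\ge1$ and every isoradial graph. We assume no periodicity, no
square-grid property and no bound on the angles, and all constants are
independent of the graph. Away from the critical point the infinite-volume
measure is unique, and below it connections decay exponentially. For
$1\le q\le4$ the transition is continuous and the critical model has the
box-crossing property. For $q>4$ it is discontinuous, and the jump of the order
parameter is the same at every vertex of every isoradial graph. Consequences
for Potts models are also given.
\end{abstract}

\section{Introduction}

\subsection{Motivation}

In the random-cluster model on a finite graph, a set $\omega$ of open edges has
probability proportional to
\[
q^{\#\text{ clusters}}\prod_{e\in\omega}y_e,\qquad y_e=\frac{p_e}{1-p_e}.
\]
The case $q=1$ is Bernoulli percolation, and integer values $q\ge2$ encode the
Potts models; see \cite{Gri06}. On the square lattice the phase diagram is
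known for all $q\ge1$. The self-dual point is critical \cite{BD12}, and the
transition is continuous for $q\le4$ \cite{DST17} and discontinuous for $q>4$
\cite{DGHMT21}.

Isoradial graphs carry natural edge-weights, which are invariant under the
star-triangle transformation \cite{Bax78,Ken04}. One expects these weights to
be critical whatever the graph. The existing proofs all require some
regularity. Beffara, Duminil-Copin and Smirnov \cite{BDS15} treated $q\ge4$.
They proved exponential decay below the isoradial weights for the free measure
when the angles are bounded away from $0$ and $\pi$, and obtained the full
statement of criticality for periodic graphs. Grimmett and Manolescu
\cite{GM14} treated $q=1$ under two assumptions: bounded angles, and the
\emph{square-grid property}, which asks that the train tracks of the graph
contain a grid with bounded spacing.

The strongest result for general $q$ is due to Duminil-Copin, Li and Manolescu
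\cite{DLM18}. They found the phase diagram of doubly periodic graphs for all
$q\ge1$, and observed that their proof adapts to the two assumptions of
\cite{GM14}. Recent work on universality \cite{HM26} is again restricted to
periodic graphs, and names degenerate angles and the absence of a grid as the
two obstacles to going further. The case $q=2$ is special, since discrete
holomorphicity gives crossing estimates far beyond the periodic setting
\cite{CS12,Mah23}.

In this article we remove all of these assumptions, for all $q\ge1$.

\subsection{Statement of the results}

An \emph{isoradial graph} $G$ is given by a locally finite, edge-to-edge tiling
$G^\diamond$ of the plane $\bbC$ by rhombi with sides of length one. The
vertices of the tiling are coloured alternately \emph{primal} and \emph{dual}.
The edges of $G$ are the diagonals joining primal vertices, and the other
diagonals form the dual graph $G^*$. For a diagonal $e$, let
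$\theta_e\in(0,\pi)$ be the angle of its rhombus at the two corners not on $e$.
Put
\[
s(\theta)=\begin{cases}
\sin(\sigma\theta/2)&\text{if }1\le q<4,\text{ where }
 \sigma\in(0,\frac23]\text{ and }2\cos(\sigma\pi/2)=\sqrt q,\\
\theta&\text{if }q=4,\\
\sinh(\sigma\theta/2)&\text{if }q>4,\text{ where }
 \sigma>0\text{ and }2\cosh(\sigma\pi/2)=\sqrt q.
\end{cases}
\]
For $\beta>0$, the edge-weights are
\[
y_e=\beta\sqrt q\,x_e,\qquad x_e=x(\theta_e),\qquad
x(\theta)=\frac{s(\pi-\theta)}{s(\theta)}.
\]
For a bounded set $B$, we write $\phi^0_{B,\beta}$ and $\phi^1_{B,\beta}$ for
the measures on the edges whose rhombi meet $B$, all other edges being closed,
respectively open. Their limits as $B\uparrow\bbC$ are $\phi^0_{G,\beta}$ and
$\phi^1_{G,\beta}$. We omit $\beta$ when it equals $1$. The symbol $\sq$ stands
for the tiling by unit squares, whose primal graph is the square lattice.
Finally, $B(z,R)$ is the closed Euclidean ball, and $U\lra V$ means that a
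curve contained in the open edges joins $U$ to $V$.

\begin{theorem}\label{thm:decay}
Let $q\ge1$ and $\beta<1$. There exist $c,C>0$, depending only on $q$ and
$\beta$, such that for every isoradial graph, every $z\in\bbC$ and every
$R\ge1$,
\[
\phi^1_{B(z,R),\beta}\big(B(z,1)\lra\partial B(z,R)\big)\le Ce^{-cR}.
\]
In particular $\phi^1_{G,\beta}(u\lra v)\le Ce^{-c|u-v|}$ for all vertices
$u,v$.
\end{theorem}

It follows that $\beta=1$ is critical.

\begin{theorem}\label{thm:main}
Let $q\ge1$ and let $G$ be any isoradial graph.
\begin{enumerate}
\item For every $\beta\ne1$ there is a single infinite-volume measure.
\item For $\beta<1$, all clusters are almost surely finite.
\item For $\beta>1$, there is almost surely exactly one infinite cluster.
\end{enumerate}
\end{theorem}

The next two theorems describe the critical point.

\begin{theorem}\label{thm:cont}
Let $1\le q\le4$ and $\beta=1$. There exists $n_0=n_0(q)$ such that the
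following holds for every isoradial graph $G$.
\begin{enumerate}
\item $\phi^0_G=\phi^1_G=:\phi_G$, and almost surely all clusters are finite.
\item Let $\rho\ge1$ and $n\ge n_0$. Let $\calR$ be a $\rho n\times n$
rectangle in any position, and $\calR^+$ its $n$-neighbourhood. Let $H$ be the
event that an open curve in $\calR$ crosses it lengthwise. Then, with
$c=c(q,\rho)>0$,
\begin{equation}\label{eq:rsw}
c\le\phi^0_{\calR^+}(H)\le\phi^1_{\calR^+}(H)\le1-c .
\end{equation}
\item For every vertex $u$ of $G$ and every $R\ge n_0$, with $C=C(q)$,
\[
C^{-1}\le\frac{\phi_G(u\lra\partial B(u,R))}
{\phi_\sq(0\lra\partial B(0,R))}\le C .
\]
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:disc}
Let $q>4$ and $\beta=1$. There exist $c,C>0$, depending only on $q$, such that
the following holds for every isoradial graph $G$.
\begin{enumerate}
\item $\phi^0_G(B(z,1)\lra\partial B(z,R))\le Ce^{-cR}$ for all $z\in\bbC$ and
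$R\ge1$.
\item $\phi^1_G(u\lra\infty)=\phi^1_\sq(0\lra\infty)>0$ for every vertex $u$ of
$G$.
\end{enumerate}
\end{theorem}

The value of the jump on the square lattice was found by Baxter \cite{Bax82}
and has recently been established by D'Alimonte \cite{DA26}. With that result,
the second item becomes
\[
\phi^1_G(u\lra\infty)=\prod_{m\ge1,\ 4\nmid m}(1-e^{-\sigma\pi m}).
\]

Theorems~\ref{thm:decay} and~\ref{thm:main} answer the questions in item~5 of
\cite[Section~1.3]{BDS15}, on removing periodicity and bounded angles.
Theorem~\ref{thm:disc} answers Question~3 there, for all $q>4$. To our
knowledge, Theorems~\ref{thm:main} and~\ref{thm:cont} are new even for
percolation on graphs with bounded angles.

Rather than look for a grid inside $G$, we insert one. We add tracks that
create a patch of square lattice around a given vertex, and then push them far
away by star-triangle transformations. Each track displaces clusters by a
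Euclidean distance with an exponential tail, uniformly in the angles. This
bounds clusters of $G$ from above by clusters of the square lattice. For
crossing estimates we also need a bound from below, which we get by counting
the clusters that separate two vertices.

Several ingredients come from earlier work. Sliding tracks, and controlling the
result by a growth process, is the method of \cite{GM14,DLM18}. The principle
that correlations between two points depend only on the tracks between them is
Baxter's $Z$-invariance \cite{Bax78}. Moving a column to the boundary in order
to change its angle was done for self-avoiding walks by Glazman and Manolescu
\cite{GlM20}. For $q\le4$, we pass from $\beta=1$ to $\beta<1$ with the
inequality of \cite{DRT19}.

\paragraph{Application to inhomogeneous models}
The only remaining hypothesis is that the rhombi cover the plane. The following
family shows that it cannot be dropped.

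\begin{corollary}\label{cor:inhom}
Let $q\ge1$ and let $(x_j)_{j\in\bbZ}$ be positive numbers. For $j+k$ even,
join $(j,k)$ to $(j+1,k\pm1)$ by an edge of weight $\beta\sqrt q\,x_j^{\pm1}$.
If $\sum_j\min(x_j,1/x_j)$ diverges at both ends, then the conclusions of
Theorem~\ref{thm:main} hold. Otherwise, for every $\beta>0$ there is an
infinite cluster with positive probability.
\end{corollary}

\paragraph{Application to Potts models}

\begin{corollary}\label{cor:potts}
Let $q\ge2$ be an integer. Consider the $q$-state Potts model on any isoradial
graph, with coupling constants $\log(1+y_e)$. It has a unique Gibbs measure if
and only if $\beta<1$, or $\beta=1$ and $q\le4$. For $q\ge5$ and $\beta=1$, the
spontaneous magnetization at every vertex equals that of the square lattice.
\end{corollary}

\subsection{Open questions}

\paragraph{1.} We use positive association throughout, and say nothing about
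$q<1$. Are the isoradial weights critical in that range?

\paragraph{2.} Theorem~\ref{thm:cont} does not identify the scaling limit. Does
the universality proved in \cite{HM26} for periodic graphs hold for all
isoradial graphs?

\paragraph{Organization of the paper.} Section~\ref{sec:basic} collects the
basic tools. Section~\ref{sec:comp} compares an arbitrary isoradial graph with
the square lattice. Theorems~\ref{thm:cont} and~\ref{thm:disc} are proved in
Section~\ref{sec:crit}, and the other statements in Section~\ref{sec:rest}.

\section{Basic features of the model}\label{sec:basic}

Until Section~\ref{sec:rest} we take $\beta=1$. The letters $c$ and $C$ denote
positive constants that depend only on $q$ and may change from line to line.

\paragraph{Tilings and tracks}
We also consider finite tilings by unit rhombi. For such a tiling $D$, the free
measure on its primal diagonals is $\phi^0_D$. Edges of a tiling are called
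\emph{sides}, to distinguish them from diagonals. A \emph{track} is a maximal
chain of rhombi glued along parallel sides, and the direction of these sides is
its \emph{transversal}. A track advances monotonically in the direction
perpendicular to its transversal. In a tiling of the plane, its midline is
therefore a simple curve separating the plane.

A diagonal $e$ has length $|e|=2\sin(\theta_e/2)$, and its rhombus has area
$a_e=\sin\theta_e$. We call $e$ \emph{short} if $\theta_e\le\pi/2$ and
\emph{long} otherwise. The definitions give $x(\theta)x(\pi-\theta)=1$ and
\begin{equation}\label{eq:elem}
|e|\le\sqrt2\,a_e\ \text{ if $e$ is short},\qquad
x_e\le Ca_e\ \text{ if $e$ is long},\qquad (\log x)'\le-c .
\end{equation}

\paragraph{Standard properties}
We use freely the FKG inequality, the domain Markov property, and monotonicity
in the edge-weights and in the boundary conditions \cite{Gri06}. Given all
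other edges, $e$ is open with probability between $y_e/(q+y_e)$ and
$y_e/(1+y_e)$. Two parallel edges are equivalent to one with
$1+y=(1+y_1)(1+y_2)$. Two edges in series are equivalent to one with
$y=y_1y_2/(q+y_1+y_2)$. Every infinite-volume measure lies between
$\phi^0_{G,\beta}$ and $\phi^1_{G,\beta}$, and these two coincide if the latter
has no infinite cluster. The dual of $\phi^0_{B,\beta}$ is the measure
$\phi^1_{B,1/\beta}$ on $G^*$. None of these facts requires periodicity.

We consider clusters of both colours, a dual cluster being a component of
dual-open edges. A connected subgraph \emph{encloses} a vertex $u$ of the
tiling if it contains $u$ or contains a circuit surrounding $u$. The finite
clusters enclosing $u$ are nested, and their colours alternate.

\begin{lemma}\label{lem:explore}
Let $B$ be a ball and $\calA$ a family of connected subgraphs of $G$ contained
in $B$. Put $p=\phi^0_B(\text{some element of $\calA$ is open})$. Let $\mu$ be
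$\phi^0_G$, or the free measure of a finite tiling that contains the rhombi of
$G^\diamond$ meeting $B$. Then
\[
\mu(\text{at least $j$ primal clusters belong to }\calA)\le p^j .
\]
The same holds for dual clusters, with $\phi^1_B$ in place of $\phi^0_B$.
\end{lemma}

\begin{proof}
By taking limits, we may assume that the tiling is finite. Reveal the clusters
not contained in $B$, and then the others one at a time. Whenever a cluster has
been revealed completely, the rest of the configuration has the free law on a
subgraph of $B$. It thus contains an open element of $\calA$ with probability
at most $p$. The dual statement is proved in the same way.
\end{proof}

A ball may contain arbitrarily many vertices. The next lemma replaces the union
bound over vertices by a bound weighted by area.

\begin{lemma}\label{lem:area}
Fix at most one diagonal in each rhombus of a tiling, and declare a random set
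of these diagonals open. Assume that each long diagonal $e$ is open with
probability at most $Ka_e$ given the others. Assume also that
$\mathbb P(v\lra\partial B(v,L))\le\varepsilon$ for every vertex $v$. Then
\[
\mathbb P\big(B(z,3)\lra\partial B(z,L+20)\big)\le C(1+K)\varepsilon
\qquad\text{for all }z\in\bbC .
\]
\end{lemma}

\begin{proof}
Let $F_e$ be the event that an endpoint of $e$ is connected to distance $L$
without using $e$. It does not depend on the state of $e$, and has probability
at most $2\varepsilon$. Take a self-avoiding open path realizing the event in
the statement, and stop it as soon as its length is at least $1$. This piece
lies in $B(z,8)$, and $F_e$ occurs for each of its edges. So either there is an
open long diagonal $e\subset B(z,8)$ for which $F_e$ occurs, or, by
\eqref{eq:elem},
\[
\sum_{e\subset B(z,8)}a_e\mathbf 1_{F_e}\ge1/\sqrt2 .
\]
Since $\sum_{e\subset B(z,8)}a_e\le81\pi$, a union bound and Markov's
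inequality give the result.
\end{proof}

\paragraph{The square lattice}
We take two results as input.
\begin{itemize}
\item For $1\le q\le4$, one has $\phi^0_\sq=\phi^1_\sq$, and \eqref{eq:rsw}
holds for the square tiling \cite{DST17}.
\item For $q>4$, one has $\phi^0_\sq(0\lra\partial B(0,R))\le Ce^{-cR}$ and
$\phi^1_\sq(0\lra\infty)>0$ \cite{DGHMT21}.
\end{itemize}
We use the usual consequences of \eqref{eq:rsw}. In particular, a large annulus
of fixed modulus contains a circuit of either prescribed colour with
probability bounded below, whatever the configuration at a comparable distance
from it.

\paragraph{The star-triangle transformation}
Three rhombi around a vertex of degree three fill a hexagon. A \emph{flip}
replaces them by the other tiling of this hexagon. It deletes the old centre
and creates a new centre $t$ of the opposite colour. The diagonals having the
colour of $t$ form a triangle before the flip, and a star centred at $t$ after
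it. The angles $\theta_0,\theta_1,\theta_2$ of the three star edges add up to
$\pi$, and their weights satisfy
\begin{equation}\label{eq:yb}
x_0x_1x_2=\sqrt q+x_0+x_1+x_2 .
\end{equation}
Update the configuration as follows, where ``open'' refers to the colour of
$t$.
\begin{itemize}
\item If some edge of the triangle is open, join $t$ to the endpoints of the
open edges, and to nothing else.
\item Otherwise open at most one star edge, choosing edge $j$ with probability
$x_j/(x_0x_1x_2)$.
\end{itemize}
This rule maps the free measure of a finite tiling to that of the flipped
tiling. It preserves the primal and dual connections, inside the hexagon,
between the six corners \cite[Section~2]{DLM18}.

A flip thus induces a colour-preserving bijection between the clusters before
and after it, apart from clusters reduced to the old or the new centre.
Corresponding clusters have the same vertices, except possibly for the two
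centres. They also enclose the same vertices, again with this exception,
because rerouting a circuit inside the hexagon does not change its winding
number around a vertex outside the cluster.

\paragraph{Columns and strips}
Given angles $\alpha_j\in(-\pi/2,\pi/2)$, $j\in\bbZ$, form vertical
\emph{columns} side by side, the $j$-th being a stack of rhombi with sides $i$
and $e^{i\alpha_j}$. Its width is $\cos\alpha_j$, and it is \emph{square} if
$\alpha_j=0$. The columns are separated by vertical \emph{lines}, and the
tracks with vertical transversal are called \emph{rows}. When the columns cover
the plane we speak of a \emph{column tiling}. A \emph{strip} is a union of
finitely many consecutive columns.

In a strip $S$, all primal edges of a given row are closed with conditional
probability bounded below. The free measure factorizes across such a row. This
has the following consequence.
\begin{itemize}
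\item[($*$)] Keep the $2N$ central rows of $S$, attach a finite graph along the
top and another along the bottom, and take the free measure. As $N\to\infty$,
the law of the primal clusters meeting a given finite set converges to their
law under the free measure $\phi^0_S$, whatever the attached graphs.
\end{itemize}

\section{A comparison with the square lattice}\label{sec:comp}

A \emph{convex tiling} is a finite tiling of a convex polygon. Our first lemma
appears in \cite[Section~4.1]{dT07} for tilings with finitely many angles. We
give a proof without this restriction.

\begin{lemma}\label{lem:convex}
Every finite set of rhombi of $G^\diamond$ is part of a convex tiling.
\end{lemma}

\begin{proof}
We may assume that the union $K$ of these rhombi is connected. Only finitely
many tracks contain a rhombus of $K$. Delete from the plane the midlines of all
other tracks, and let $U$ be the component containing $K$. The difference of
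two vertices is a signed sum of the transversals of the tracks separating them,
so $U$ is bounded. It is simply connected because the deleted curves are
unbounded. As it lies on one side of each deleted curve, it contains all, a
half, a quarter or none of each rhombus. Gluing the rhombi that meet $U$ along
the sides that meet $U$ therefore gives an abstract flat disc $\Delta\supset K$.

Traversed counterclockwise, $\partial U$ follows a periodic sequence of tracks
$T_m$, and turns left from each to the next. Let $\nu_m$ be the argument of the
transversal of $T_m$ pointing out of $U$, lifted so that
$0<\nu_{m+1}-\nu_m<\pi$. Let $\Theta_j$ be the argument of the $j$-th side of
$\partial\Delta$, lifted according to the turning of $\partial\Delta$. It
increases by $2\pi$ over one period. Each side of $\partial\Delta$ is an outer
side of some $T_m$, and for a suitable choice of the lifts its argument lies in
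$(\nu_m,\nu_m+\pi)$. Hence
\begin{equation}\label{eq:turn}
\Theta_k>\Theta_j-\pi\qquad\text{whenever }j<k .
\end{equation}

If $\Theta_{j+1}<\Theta_j$, then by \eqref{eq:turn} the interior angle between
these two sides lies in $(\pi,2\pi)$, and we glue a rhombus into the notch.
This exchanges $\Theta_j$ and $\Theta_{j+1}$ and preserves \eqref{eq:turn}. It
also reduces by one the number of inversions per period, which is finite. We
end with a flat disc whose boundary is locally convex and turns by $2\pi$. Such
a disc is isometric to a convex polygon.
\end{proof}

A path of sides is \emph{monotone} if all its steps have positive scalar
product with a common vector. Let $D$ be a convex tiling and $\tau$ a unit
vector, which we picture as pointing up. A \emph{$\tau$-cut} is a path of sides
from a leftmost to a rightmost point of $D$, all of whose steps move strictly
to the right. Any path whose steps move strictly to the right extends to a cut,
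since from a vertex that is not rightmost some side leads to the right. The
second item below is known in more regular settings \cite{Ken02,BdT11}.

\begin{lemma}\label{lem:cuts}
\begin{enumerate}
\item Let $P$ be a $\tau$-cut of $D$ other than the upper boundary. Then either
some rhombus above $P$ has two sides on $P$, or $P$ is the lower side of a
track with transversal $\tau$.
\item Any two vertices of $G^\diamond$ are joined by a monotone path.
\end{enumerate}
\end{lemma}

\begin{proof}
1. A step of $P$ that is not on the upper boundary has a rhombus above it. This
rhombus leans right, leans left, or has vertical sides. If it leans right, it
contains the upward direction at the end of the step. There is then a next
step, and its rhombus leans right or left. In the second case the two rhombi
coincide. Rhombi leaning left behave symmetrically. So the first alternative
holds as soon as some rhombus leans. If none does, then all steps carry rhombi
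with vertical sides, because such a step cannot be adjacent to a step on the
upper boundary. This is the second alternative.

2. Let $u\ne v$ be at graph distance $d$ in $G^\diamond$. Let $D$ be a convex
tiling containing the rhombi that meet $B(u,d+1)$. Suppose that no monotone
path of $D$ joins $u$ and $v$. Then, for each $\tau$, the vertex $v$ is
strictly on the same side of all $\tau$-cuts through $u$. Indeed, if $v$ were
between two of them, a monotone path from $v$ heading towards the vertical line
through $u$ would hit one of the two, and could follow it to $u$.

Put $\epsilon(\tau)=\pm1$ according to whether $v$ is above or below these
cuts. A $\tau$-cut extends along the boundary to a $\tau'$-cut for all $\tau'$
near $\tau$, so $\epsilon$ is locally constant on the circle. But
$\epsilon(-\tau)=-\epsilon(\tau)$, a contradiction.

So there is a monotone path in $D$. Rotate so that it moves to the right and no
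side of $D$ is vertical. There is a function on the vertices of $D$ that
increases by $1$ along each side traversed to the right. Hence the path has at
most $d$ steps, and it lies in $G^\diamond$.
\end{proof}

\paragraph{Inserting a track and sweeping it out}
Let $P$ be a $\tau$-cut of $D$. Keep the part of $D$ on or below $P$, which we
call the \emph{fixed part}. Translate the part above $P$ by $\tau$, and fill
the gap with a track. This gives a convex tiling $D[P]$, which we colour
consistently with the fixed part.

Suppose that a rhombus above $P$ has two sides on $P$. Call its left, bottom,
right and top corners $v_1,b,v_2,t$. Let $P'$ be the cut passing through $t$
instead of $b$. Then $D[P']$ is obtained from $D[P]$ by flipping the hexagon
\[
v_1,\quad b,\quad v_2,\quad v_2+\tau,\quad t+\tau,\quad v_1+\tau .
\]
This flip deletes $b+\tau$ and creates $t$. In the second case of
Lemma~\ref{lem:cuts}.1 we simply have $D[P]=D[P+\tau]$.

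Repeating these moves, we bring the cut to the upper boundary. We call this a
\emph{sweep}. It turns $D[P]$ into $D$ with one track added along the boundary.
A sweep changes neither the rhombi of the fixed part nor the configuration on
them, and it deletes no vertex of the fixed part.

\begin{lemma}\label{lem:growth}
There exists $C_1=C_1(q)$ with the following property. Let $D_0,\dots,D_m$ be
convex tilings, each obtained from the previous one by inserting a track, with
a vertex $u$ always in the fixed part. Let $n$ be an integer with $m\le4n$.
Take a configuration on a finite tiling containing $D_m$, and sweep out the $m$
tracks in reverse order, the $k$-th within $D_k$. With probability at least
$1-e^{-n}$, every cluster that encloses $u$ and is contained in $B(u,n)$
becomes a cluster contained in $B(u,C_1n)$.
\end{lemma}

\begin{proof}
Consider first one sweep, and a flip as above. The star at $t$ has leaves $b$,
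$v_1+\tau$ and $v_2+\tau$. Give the edge $tb$ the index $0$. If no edge of the
triangle is open, then by \eqref{eq:yb} the edge $tb$ is opened with
probability
\[
\frac1{x_1x_2}=\frac{x(\theta_2+\theta_0)}{x(\theta_2)}
\le e^{-c\theta_0}\le e^{-c|t-b|}.
\]
Here we used $\theta_0+\theta_1+\theta_2=\pi$ and \eqref{eq:elem}. This
probability is also at most $x_0/\sqrt q$.

We make these choices in advance. In each rhombus of $D$ without vertical
sides, \emph{mark} the diagonal $bt$ independently with the above probability.
When no edge of the triangle is open, we open $tb$ exactly if it is marked.

Follow a cluster $\calC$ enclosing $u$ through the sweep. A vertex that was
present initially can belong to the cluster only if it belonged to $\calC$.
Suppose that a created vertex $t$ belongs to it. One possibility is that $t$ is
joined to $v_1+\tau$ or to $v_2+\tau$. These two vertices were present
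initially, so $t$ is then within distance $2$ of $\calC$. The other possibility
is that $t$ is joined only to $b$. Then $b$ is in the cluster and $bt$ is
marked. By induction:
\begin{quote}
every vertex of the final cluster is joined by a possibly empty path of marked
diagonals to a vertex within distance $2$ of $\calC$.
\end{quote}

A vertex is the bottom of at most one rhombus, namely the one containing the
upward direction. Likewise it is the top of at most one. Marked diagonals
therefore form disjoint paths, and a given vertex is joined by them to distance
$L$ with probability at most $2e^{-cL}$. A long diagonal $e$ is marked with
probability at most $Ca_e$, so Lemma~\ref{lem:area} applies. Write $z\to z'$ if
$B(z,3)$ meets $B(z',1)$ or is joined to it by marked diagonals. We obtain
\begin{equation}\label{eq:jump}
\mathbb P(z\to z')\le Ce^{-c|z-z'|},
\end{equation}
uniformly in the tiling and in $\tau$.

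Now take $u=0$ and perform all the sweeps, with independent marks. Let
$X_0=\bbZ^2\cap B(0,n+1)$. Let $X_k$ be the set of $z'\in\bbZ^2$ such that
$z\to z'$ in the $k$-th sweep performed, for some $z\in X_{k-1}$. After $k$
sweeps, every vertex of a cluster under consideration is within distance $1$ of
$X_k$. With $c$ as in \eqref{eq:jump}, there is $M=M(q)$ such that
\[
\bbE\sum_{z\in X_m}e^{c|z|/2}\le M^m\sum_{z\in X_0}e^{c|z|/2}.
\]
The right-hand side is at most $e^{Cn}$, and Markov's inequality concludes the
proof.
\end{proof}

An inserted patch of squares receives boundary conditions from the rest of the
tiling. For $q>4$ these could select the wrong phase. The next lemma rules this
out.

\begin{lemma}\label{lem:strip}
Let $\ell$ be a line of a strip $S$, and $w$ the width of the part of $S$ to
the right of $\ell$. Let $A$ be an event determined by the primal clusters
meeting some finite set. Assume that $A$ is an increasing function of the
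configuration to the left of $\ell$, and of the partition of the primal
vertices of $\ell$ induced by open paths to the right of $\ell$. Then
$\phi^0_S(A)\le\phi^0_{S'}(A)$, where $S'$ is obtained by replacing the part to
the right of $\ell$ by at most $1+Cw$ square columns.
\end{lemma}

\begin{proof}
The operations below are performed on truncated strips. By $(*)$, their effect
near the two ends disappears in the limit.

Exchanging two adjacent columns to the right of $\ell$ does not change the
probability of $A$. Indeed, if their angles differ, they form a notch at the
top or at the bottom. Fill it with a rhombus and push this rhombus to the other
end by flips. This exchanges the columns and deletes only vertices of their
common line.

Next consider the rightmost column, and let $L$ be its left line. Each primal
vertex on its right line has two edges, of weights $\sqrt q\,x$ and
$\sqrt q/x$ for some $x>0$, leading to consecutive primal vertices of $L$. The
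column is thus equivalent to a chain of edges along $L$, each of weight
\[
\frac q{q+\sqrt q\,(x+1/x)}\le y_*:=\frac q{q+2\sqrt q},
\]
with equality for a square column. So replacing it by a square column can only
increase the probability of $A$.

The same is true of a block of rightmost columns whose total width is at most a
small constant $\delta=\delta(q)$. In each of these columns, short and long
edges alternate. The short edges form disjoint paths across the block, one from
each primal vertex of its left line $L$. Contract them, which can only increase
the probability of $A$. Between two consecutive primal vertices of $L$ there
remains one long edge from each column, of weight at most $C\cos\alpha_j$.
These edges are parallel, and their combined weight is at most
$e^{C\delta}-1\le y_*$.

Finally, divide the columns to the right of $\ell$ into at most $1+2w/\delta$
groups, each being a single column or having total width at most $\delta$. Move
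each group in turn to the right end, and replace it by a square column.
\end{proof}

\paragraph{Inserting a grid around a path}
Let $\gamma$ be a path from $u$ to $v$ in a convex tiling $D_0$, whose steps
have positive real part. We allow $u=v$. Let $\bbL(\gamma)$ be the column
tiling that contains $\gamma$, has one column for each step of $\gamma$, and
has square columns elsewhere.

Extend $\gamma$ to an $i$-cut $\Gamma$. Insert $n$ tracks with $\tau=i$ along
$\Gamma,\Gamma+i,\dots$, and $n$ tracks with $\tau=-i$ along
$\Gamma,\Gamma-i,\dots$. They form a \emph{band}, consisting of $2n$ rows of a
strip, which runs across the whole polygon. The vertical segment through $v$
across the band extends to a $1$-cut, which cannot enter the band again. Insert
a track along this cut, which adds a square column to the band. Repeat until
there are $n$ such columns to the right of $v$, and do the same to the left of
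$u$.

All these insertions keep $\gamma$ in the fixed part. The resulting tiling
$D_{4n}$ contains a piece of $\bbL(\gamma)$, and this piece exhausts
$\bbL(\gamma)$ as $n\to\infty$.

We can now state the main result of this section. For a dual vertex $u$, let
$O_u$ be the event that an open circuit surrounds $u$.

\begin{proposition}\label{prop:comp}
Let $q\ge1$, $n\ge2$ and $R\ge C_1n$. Let $I$ be a straight segment made of
sides of $G^\diamond$, possibly reduced to a vertex, and let $u$ be a vertex of
$I$. Place the square tiling so that it contains $I$ with the same colours.

There exist a finite tiling $\hat D$, containing the rhombi of $G^\diamond$
that meet $B(u,R)$, and a coupling of $\omega\sim\phi^0_\sq$ with
$\hat\omega\sim\phi^0_{\hat D}$, such that the following holds with probability
at least $1-2e^{-n}$. The clusters of $\omega$ that enclose $u$ and lie in
$B(u,n-1)$ correspond to distinct clusters of $\hat\omega$ that enclose $u$ and
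lie in $B(u,C_1n)$. Corresponding clusters have the same colour and contain the
same vertices of $I$.

If $u$ is dual, one can also ensure that
$\phi^0_{\hat D}(O_u)\le\phi^0_\sq(O_u)+e^{-n}$.
\end{proposition}

\begin{proof}
Rotate so that $I$ is horizontal. By Lemma~\ref{lem:convex}, choose a convex
tiling $D_0$ containing $I$ and the rhombi that meet $B(u,R)$. Insert a grid
around $\gamma=I$. Then $D_{4n}$ contains a rectangle $W\supset B(u,n)$ tiled
by squares.

Continue by inserting $N$ further square columns on each side of $W$, and then
$N'$ further rows on each side of the band. These insertions keep $W$ in the
fixed part. Call the result $T$. Its band is a piece of a strip $S$ that does
not depend on $N'$. By $(*)$, the measure $\phi^0_T$ converges to $\phi^0_S$ as
$N'\to\infty$.

Apply Lemma~\ref{lem:strip} to the right of $W$, and its mirror image to the
left of $W$. This shows that on $W$ the measure $\phi^0_S$ is dominated by the
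free measure of a strip of squares, hence by $\phi^0_\sq$. On the other hand,
$\phi^0_S$ dominates the free measure of the box of squares extending a
distance $N$ beyond $W$. Choosing $N$ and then $N'$ large, we can therefore
couple $\phi^0_T$ and $\phi^0_\sq$ so that they agree on $W$ with probability
at least $1-e^{-n}$.

Now sweep out all the inserted tracks in reverse order. Call the final tiling
$\hat D$; it contains $D_0$. No vertex of $I$ is ever deleted. The sweeps that
take us from $T$ back to $D_{4n}$ do not change the configuration on $W$, and
Lemma~\ref{lem:growth} controls the remaining $4n$ sweeps. This proves the
first claim.

Flips preserve $O_u$, so $\phi^0_{\hat D}(O_u)=\phi^0_T(O_u)$. This tends to
$\phi^0_S(O_u)$ as $N'\to\infty$. Lemma~\ref{lem:strip}, applied on both sides
of the line through $u$, gives $\phi^0_S(O_u)\le\phi^0_\sq(O_u)$.
\end{proof}

\section{Proofs of Theorems~\ref{thm:cont} and~\ref{thm:disc}}\label{sec:crit}

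\begin{proof}[Proof of Theorem~\ref{thm:disc}]
Apply Proposition~\ref{prop:comp} with $I=\{u\}$, where $u$ is primal. With
probability at least $1-Ce^{-cn}$, the cluster of $u$ lies in $B(u,n-1)$ for
$\omega$, and hence in $B(u,C_1n)$ for $\hat\omega$. Since $\phi^0_{\hat D}$
dominates $\phi^0_{B(u,R)}$ and $R$ is arbitrary, we get
$\phi^0_G(u\lra\partial B(u,L))\le Ce^{-cL}$ for all $L$.
Lemma~\ref{lem:area} now gives the first item.

A dual vertex $u$ lies in an infinite dual cluster if and only if $O_u$ fails.
By duality, the second item therefore amounts to
$\phi^0_G(O_u)=\phi^0_\sq(O_u)$ for every $G$ and every dual vertex $u$. The
last claim of Proposition~\ref{prop:comp} gives
\[
\phi^0_{B(u,R)}(O_u)\le\phi^0_\sq(O_u)+e^{-n}.
\]
Conversely, all primal clusters are finite under $\phi^0_\sq$. So with
probability $\phi^0_\sq(O_u)-o(1)$ as $n\to\infty$, one of them encloses $u$
and lies in $B(u,n-1)$. Proposition~\ref{prop:comp} and Lemma~\ref{lem:explore}
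then give
\[
\phi^0_{B(u,C_1n)}(O_u)\ge\phi^0_\sq(O_u)-o(1).
\]
Letting $R$ and $n$ tend to infinity proves the equality.
\end{proof}

For the rest of this section we assume that $1\le q\le4$.

\begin{proof}[Proof of Theorem~\ref{thm:cont}, item 1]
Let $u$ be primal. On the square lattice, a dual cluster contained in
$B(u,n-1)$ encloses $u$ with probability at least $1-Cn^{-c}$.
Proposition~\ref{prop:comp} and the dual form of Lemma~\ref{lem:explore} give
\begin{equation}\label{eq:onearm}
\phi^1_{B(u,R)}\big(u\lra\partial B(u,R)\big)\le CR^{-c}.
\end{equation}
So $\phi^1_G$ has no infinite cluster, and it equals $\phi^0_G$. The same
argument applies to $G^*$.
\end{proof}

Let $N_{u,v}$ be the number of clusters, of either colour, that enclose $u$ but
not $v$. We need the following form of $Z$-invariance.

\begin{lemma}\label{lem:Z}
Let $\gamma$ be a path of $G^\diamond$ from $u$ to $v$ whose steps have
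positive real part. Then $N_{u,v}$ has the same law under $\phi_G$ and under
$\phi_{\bbL(\gamma)}$. So does the indicator of $u\lra v$, if $u$ and $v$ are
primal.
\end{lemma}

\begin{proof}
Take a convex tiling $D_0$ containing the rhombi that meet $B(u,n)$. Insert a
grid around $\gamma$ to get $D_{4n}$, and sweep it out to get
$\hat D\supset D_0$. Flips preserve both variables, so they have the same law
under $\phi^0_{D_{4n}}$ and under $\phi^0_{\hat D}$. By item~1, these measures
converge to $\phi_{\bbL(\gamma)}$ and $\phi_G$ as $n\to\infty$. Under either
limit, some finite cluster almost surely encloses both $u$ and $v$. Once such a
cluster lies in a given ball, both variables are determined by the edges whose
rhombi meet that ball. Their laws therefore converge too.
\end{proof}

Note that $N_{u,v}$ is at most the number of vertices of $\gamma$. Note also
that $\bbL(\gamma)$ is the square tiling when $\gamma$ is a horizontal segment.
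After a rotation, the lemma applies to every monotone path.

Write $u\sim v$ in $B$ if some connected open subgraph contained in $B$
encloses both $u$ and $v$. This is an increasing event. We shall prove that
there are $K,r_0,c>0$, depending only on $q$, such that
\begin{equation}\label{eq:two}
\phi^0_{B(u,Kr)}\big(u\sim v\text{ in }B(u,Kr)\big)\ge c
\quad\text{for all primal $u,v$ and all }r\ge\max(r_0,|u-v|).
\end{equation}

\begin{lemma}\label{lem:chain}
If \eqref{eq:two} holds for $G$ and for $G^*$, then \eqref{eq:rsw} holds for
$G$, with constants depending only on $\rho$ and on those in \eqref{eq:two}.
\end{lemma}

\begin{proof}
Put $r=n/(10K)$, with $K\ge1$ and $n$ large. Choose primal vertices
$u_0,\dots,u_m$ within distance $2$ of the long axis of $\calR$, with
$|u_j-u_{j+1}|\le r$ and $m\le30K(\rho+1)$. Take $u_0$ and $u_m$ about $n/3$
beyond the two ends of $\calR$. By the FKG inequality, with
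$\phi^0_{\calR^+}$-probability at least $c^m$ we have $u_j\sim u_{j+1}$ in
$B(u_j,n/10)$ for every $j$.

On this event, fill in the holes of each of the corresponding open subgraphs.
The union of the filled sets is connected, passes beyond both ends of $\calR$,
and avoids the lines containing its long sides. Any curve in $\calR$ between
the long sides must enter one of the filled sets, and so must meet an open
edge. Hence $H$ occurs.

For the upper bound, apply the lower bound to $G^*$ and to an $n\times n$
square inside $\calR$, crossed transversally.
\end{proof}

We first treat column tilings, whose straight lines can be used directly in
Proposition~\ref{prop:comp}.

\begin{lemma}\label{lem:column}
The estimate \eqref{eq:two}, and hence \eqref{eq:rsw}, holds uniformly over all
column tilings.
\end{lemma}

\begin{proof}
Let $I$ be a segment of one of the lines, centred at a vertex $u$, with integer
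half-length $h\ge1$. Let $n$ be a sufficiently large fixed multiple of $h$. On
the square lattice, with probability at least $0.95$, some primal cluster in
$B(u,n-1)$ encloses $u$ and avoids $I$. By Proposition~\ref{prop:comp} and
Lemma~\ref{lem:explore}, there is $K_1=K_1(q)$ such that
\begin{equation}\label{eq:seg}
\phi^0_{B(u,K_1h)}\big(\text{an open circuit in $B(u,K_1h)$ surrounds }I\big)
\ge0.9 .
\end{equation}

Now let $u$ and $v$ be primal vertices on lines $\ell$ and $\ell'$, with
$|u-v|\le r$ and $r\ge1$. If $\ell=\ell'$, then \eqref{eq:seg} suffices. By
symmetry, assume that $\ell'$ is to the right of $\ell$. Take $I\subset\ell$ as
above, with $h=\lceil K_2r\rceil$ for a constant $K_2$ to be chosen. Put
$B=B(u,K_1h)$.

We bound the $\phi^0_B$-probability that $I$ is surrounded by an open circuit
whose cluster avoids $\ell'$. Such a circuit contains an open path between
$\ell$ and $\ell'$ that joins a vertex of $\ell$ above $I$ to one below $I$.
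Call the existence of such a path $A$. Condition on the clusters meeting
$\ell'$. To the left of $\ell'$, the remaining configuration has the free law
on a subgraph of a strip $S$ whose right line is $\ell'$. Our probability is
therefore at most $\phi^0_S(A)$.

Apply Lemma~\ref{lem:strip} to the right of $\ell$, and then its mirror image
to the left of $\ell$. It shows that $\phi^0_S(A)$ is at most the
$\phi_\sq$-probability of an open vertical crossing of $[0,k]\times[-h,h]$, for
some $k\le1+Cr$. This is at most $0.1$ if $K_2$ is large enough.

Hence, with $\phi^0_B$-probability at least $0.8$, some cluster encloses $u$
and contains a vertex $z\in\ell'\cap B(u,K_1h+2)$. Let $I'\subset\ell'$ be
centred at $v$, with half-length $\lceil K_1h+2+r\rceil$, so that it contains
every possible $z$. By \eqref{eq:seg} and the FKG inequality, there is
$K=K(q)$ such that under $\phi^0_{B(u,Kr)}$, with probability at least $0.72$,
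we have both an open connected subgraph as above and an open circuit around
$I'$, all inside $B(u,Kr)$. The circuit either meets this subgraph or surrounds
it. In both cases $u\sim v$.

The dual of a column tiling is a column tiling, so Lemma~\ref{lem:chain}
applies.
\end{proof}

In a general tiling, a monotone path from $u$ to $v$ may be far longer than
$|u-v|$. Lemma~\ref{lem:Z} alone then gives no control on the size of the
clusters enclosing both vertices. We obtain this control by comparing two
expectations.

\begin{proof}[Proof of Theorem~\ref{thm:cont}, item 2]
By Lemma~\ref{lem:chain} it suffices to prove \eqref{eq:two}. Let $N_u(R)$ be
the number of clusters that enclose $u$ and lie in $B(u,R)$, and put
$m(R)=\bbE_\sq[N_0(R)]$. By \eqref{eq:rsw} for the square lattice,
\begin{equation}\label{eq:m}
\inf_{r\ge1}\big(m(\lambda r)-m(r)\big)\longrightarrow\infty
\qquad\text{as }\lambda\to\infty .
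\end{equation}
On the square lattice $N_0(n-1)\le n$. Proposition~\ref{prop:comp}, with
$R\to\infty$, therefore gives
\begin{equation}\label{eq:lower}
\bbE_G[N_u(C_1n)]\ge m(n-1)-2ne^{-n}\ge m(n-1)-1 .
\end{equation}

Next consider a column tiling $\bbL$ and vertices $u,v$ with $|u-v|\le r$,
where $r$ is at least a large constant $r_0$. A cluster counted by $N_{u,v}$
meets the segment $[u,v]$. So it either lies in $B(u,4r)$ or joins $B(u,r)$ to
$\partial B(u,4r)$. By Lemma~\ref{lem:column}, a connection of a given colour
across this annulus has probability at most $1-c$. By Lemma~\ref{lem:explore},
applied to larger and larger balls, the number of crossing clusters has a
geometric tail. Thus
\begin{equation}\label{eq:few}
\bbE_{\bbL}[N_{u,v}]\le\bbE_{\bbL}[N_u(4r)]+C .
\end{equation}

Now let $u,v$ be primal vertices of $G$ with $|u-v|\le r$ and $r\ge r_0$. By
Lemma~\ref{lem:cuts} they are joined by a monotone path $\gamma$. Rotate so
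that its steps have positive real part, and put $\bbL=\bbL(\gamma)$. Let
$u'=u+i(\lfloor4r\rfloor+1)$, which is joined to $u$ by a straight path in
$\bbL$. No cluster contained in $B(u,4r)$ encloses $u'$, so
$N_u(4r)\le N_{u,u'}$. Using Lemma~\ref{lem:Z} and \eqref{eq:few} twice each,
we find
\begin{equation}\label{eq:upper}
\bbE_G[N_{u,v}]=\bbE_{\bbL}[N_{u,v}]
\le\bbE_{\bbL}[N_{u,u'}]+C
=\bbE_\sq[N_{u,u'}]+C\le m(20r)+2C .
\end{equation}

Let $B=B(u,C_1n)$, and let $M$ be the number of clusters in $B$ that enclose
both $u$ and $v$. Then $M\ge N_u(C_1n)-N_{u,v}$. By \eqref{eq:m},
\eqref{eq:lower} and \eqref{eq:upper}, we have $\bbE_G[M]\ge3$ for
$n=\lceil\lambda r\rceil$, where $\lambda$ is large and depends only on $q$.

Since colours alternate, at least $(M-1)/2$ of these clusters are primal. The
expected number of primal ones is thus at least $1$. By
Lemma~\ref{lem:explore}, it is at most $\sum_{j\ge1}p^j$, where
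$p=\phi^0_B(u\sim v\text{ in }B)$. Hence $p\ge1/2$, which is \eqref{eq:two}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cont}, item 3]
Write $\pi^G_u(R)=\phi_G(u\lra\partial B(u,R))$, and $\pi(R)$ for its value on
the square lattice. Let $\asymp$ denote equality up to factors depending only
on $q$. Gluing with circuits in annuli, \eqref{eq:rsw} gives in the usual way,
for large $R$ and any $G$,
\[
\pi^G_u(2R)\asymp\pi^G_u(R),\qquad
\phi_G(u\lra v)\asymp\pi^G_u(R)\,\pi^G_v(R)\quad\text{if }R\le|u-v|\le2R .
\]
Proposition~\ref{prop:comp} gives $\pi^G_u(C_1n+1)\le\pi(n-1)+2e^{-n}$. Since
$\pi(R)\ge cR^{-C}$, it follows that $\pi^G_u(R)\le C\pi(R)$ for all $G$ and
$u$.

Given this upper bound, it is enough to find a primal vertex $v$ with
$R\le|u-v|\le2R$ and $\phi_G(u\lra v)\ge c\,\pi(R)^2$. In a column tiling, take
$v$ on the line through $u$ and apply Lemma~\ref{lem:Z}. This proves the lower
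bound at every vertex of every column tiling. In general, take any such $v$ and
a monotone path $\gamma$ from $u$ to $v$. Then
$\phi_G(u\lra v)=\phi_{\bbL(\gamma)}(u\lra v)\asymp\pi(R)^2$.
\end{proof}

\section{Proofs of the remaining theorems and corollaries}\label{sec:rest}

Fix $\beta<1$. Constants may now depend on $\beta$ as well as on $q$. Let
$A_z$ be the event $B(z,n)\lra\partial B(z,2n)$.

\begin{lemma}\label{lem:finite}
For every $q\ge1$, the probability $\phi^1_{B(z,8n),\beta}(A_z)$ tends to $0$
as $n\to\infty$, uniformly in $G$ and $z$.
\end{lemma}

\begin{proof}[Proof for $q\le4$]
We use \cite[Theorem~1.1]{DRT19}. It implies that for a random-cluster measure
with $q\ge1$ on a finite graph, an increasing event $A$, and a decision tree
determining $A$,
\[
\operatorname{Var}(\mathbf 1_A)\le
\sum_e\delta_e\operatorname{Cov}(\mathbf 1_A,\omega_e),
\]
where $\delta_e$ is the probability that the tree reveals $e$.

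Work under $\phi^1_{B(z,8n),\beta'}$ with $\beta'\le1$, and let $f(\beta')$ be
the probability of $A_z$. For $r\in[n,2n]$, the event $A_z$ is determined by
exploring, among the edges meeting $B(z,2n)$, the clusters that meet
$\partial B(z,r)$. An edge at distance more than $\sqrt n+2$ from this circle
is revealed only if one of its endpoints is connected to distance $\sqrt n$. By
\eqref{eq:onearm}, the average of $\delta_e$ over $r$ is at most $Cn^{-c}$.
The covariances are nonnegative and add up to $\beta'f'(\beta')$, so
\[
\beta'\frac{d}{d\beta'}\log\frac f{1-f}\ge c\,n^c .
\]
By \eqref{eq:rsw} we have $f(1)\le1-c$ for large $n$. Integration gives
$f(\beta)\le C\beta^{cn^c}$.
\end{proof}

For $q>4$ we have information only on the free measure. The classical route to
the wired measure uses convexity of the free energy and periodicity, as in
\cite{Gri06,BDS15}. We use a finite-volume form of that argument, together with
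a coupling.

\begin{proof}[Proof for $q>4$]
Take $z=0$, and write $B_r=B(0,r)$.

\emph{Step 1: a domain with a short boundary.} For $r\in[6n,7n]$, let $\Lambda$
be the union of the closed faces of $G$ whose dual vertices lie in $B_r$. Its
boundary $\partial\Lambda$ consists of the edges $e$ such that $e^*$ has
exactly one endpoint in $B_r$. The integral over $r$ of the length of
$\partial\Lambda$ is at most
\[
\sum_{e\subset B_{8n}}|e|\,|e^*|=2\sum_{e\subset B_{8n}}a_e\le Cn^2 .
\]
Fix $r$ such that this length is at most $Cn$. Every component of
$\partial\Lambda$ contains a circuit, which surrounds a face and so has length
at least $1$. There are thus at most $Cn$ components.

Let $\phi^0_{\beta'}$ and $\phi^1_{\beta'}$ be the measures on the graph
$\Lambda$ with $\partial\Lambda$ free, respectively wired into one vertex. Let
$Z^0$ and $Z^1$ be their partition functions. Let $\kappa$ be the number of
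clusters meeting $\partial\Lambda$. It is at most the number of components of
$\partial\Lambda$ plus the number of its closed edges. By \eqref{eq:elem}, an
edge $e$ is closed with probability at most $q/(q+y_e)\le C|e|$. Hence
$\phi^0_\beta(\kappa)\le Cn$.

\emph{Step 2: few discrepancies.} Put
$F(\beta')=\log(Z^0/Z^1)=-\log\phi^0_{\beta'}(q^{1-\kappa})$. Then $F(1)\ge0$,
and $F(\beta)\le Cn$ by Jensen's inequality. If $|\omega|$ is the number of
open edges, then
$-\beta'F'(\beta')=\phi^1_{\beta'}(|\omega|)-\phi^0_{\beta'}(|\omega|)$. So
there exists $\beta'\in[\beta,1]$ with
\begin{equation}\label{eq:discr}
\phi^1_{\beta'}(|\omega|)-\phi^0_{\beta'}(|\omega|)\le Cn .
\end{equation}

\emph{Step 3: a coupling.} Sample $\omega^0\sim\phi^0_{\beta'}$ and
$\omega^1\sim\phi^1_{\beta'}$ edge by edge, according to their conditional laws
and using the same uniform variables. Then $\omega^0\le\omega^1$, and each edge
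may be chosen as a function of what has already been revealed.

Put $L=n^{1/3}$, and $r_j=5n-2jL$ for $1\le j\le J=\lfloor n/L\rfloor$. Let
$H_j$ be the set of vertices that are not connected in $\omega^0$ to a vertex
outside $B_{r_j}$. These sets decrease with $j$. We explore from the outside,
so that after stage $j$ we have revealed exactly the edges with an endpoint
outside $H_j$.

The edges with exactly one endpoint in $H_j$ are closed in $\omega^0$. Let
$k_j$ be the number of them that are open in $\omega^1$. Given the first $j$
stages, the law of $\omega^1$ on $H_j$ has boundary conditions that wire at
most $k_j$ vertices. Its density with respect to the free measure on $H_j$ is
therefore at most $q^{k_j}$.

Let $j^*$ be the first $j$ such that $k_j\le n^{2/3}$ and $H_j$ contains all
vertices of $B_{2n+2}$. This is a stopping time, so Theorem~\ref{thm:disc}
gives
\begin{equation}\label{eq:stop}
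\mathbb P(\omega^1\in A_0,\ j^*\text{ exists})
\le q^{n^{2/3}}\phi^0_G(A_0)\le q^{n^{2/3}}Cn^2e^{-cn}.
\end{equation}

Let $\calG$ be the event that every cluster of $\omega^0$ meeting $B_{5n}$ has
diameter less than $L$. By Theorem~\ref{thm:disc}, it fails with probability at
most $Cn^2e^{-cL}$. On $\calG$, the set $H_j$ contains all vertices of
$B_{r_j-L}$. For large $n$, the sets of edges counted by the different $k_j$
are then disjoint, and $\sum_jk_j\le|\omega^1|-|\omega^0|$. By \eqref{eq:discr}
and Markov's inequality,
\[
\mathbb P(\calG,\ j^*\text{ does not exist})\le\frac{Cn}{Jn^{2/3}}
\le Cn^{-1/3}.
\]
Together with \eqref{eq:stop}, this shows that $\phi^1_{\beta'}(A_0)\to0$
uniformly. Finally, $\phi^1_{B_{8n},\beta}(A_0)\le\phi^1_{\beta'}(A_0)$ by
monotonicity.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:decay}]
Fix a small absolute constant $\varepsilon>0$, and choose $n$ such that the
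probability in Lemma~\ref{lem:finite} is at most $\varepsilon$. Divide the
plane into squares of side $n$, and let $R$ be a large multiple of $n$. An open
curve from $B(z,1)$ to $\partial B(z,R)$ yields a self-avoiding chain of
$m=\lfloor R/(10n)\rfloor$ neighbouring squares in $B(z,R/2)$, starting near
$z$, such that $A_{z'}$ occurs at each of their centres $z'$.

There are at most $C8^m$ such chains. Each contains at least $m/2000$ centres
at mutual distance more than $20n$. By the domain Markov property, the events
at these centres all occur with probability at most $\varepsilon^{m/2000}$. For
small $\varepsilon$, the total probability decays exponentially in $m$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For $\beta<1$, Theorem~\ref{thm:decay} shows that $\phi^1_{G,\beta}$ has no
infinite cluster. It is therefore the only infinite-volume measure. Uniqueness
for $\beta>1$ follows by duality.

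Let $\beta>1$. A dual circuit surrounding $B(0,k)$ meets the positive real axis
at some point $j\ge k$, and has diameter at least $j$. By
Theorem~\ref{thm:decay} for $G^*$, the probability that there is such a circuit
tends to $0$ as $k\to\infty$. So there is almost surely an infinite primal
cluster. There is only one, since two would be separated by an infinite dual
cluster.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:inhom}]
Choose $\alpha_j\in(-\pi/2,\pi/2)$ with $x(\pi/2+\alpha_j)=x_j$. The model is
then the isoradial one on the columns with angles $\alpha_j$, and
$\cos\alpha_j$ is comparable to $\min(x_j,1/x_j)$. If the series diverges at
both ends, the columns cover the plane and Theorem~\ref{thm:main} applies. If
it converges at one end, follow the heavier edge in each column towards that
end. This path is open with probability at least $\prod_ey_e/(q+y_e)>0$.
\end{proof}

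\begin{proof}[Proof of Corollary~\ref{cor:potts}]
By the Edwards--Sokal coupling \cite{Gri06}, the spontaneous magnetization at
$u$ is a multiple of $\phi^1_{G,\beta}(u\lra\infty)$, by a positive factor
depending only on $q$. The Gibbs measure is unique if and only if this quantity
vanishes for all $u$. The claims now follow from Theorems~\ref{thm:main},
\ref{thm:cont} and~\ref{thm:disc}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Bax78}
R.~J. Baxter, \emph{Solvable eight-vertex model on an arbitrary planar
lattice}, Philos. Trans. Roy. Soc. London Ser. A, 289 (1978), 315--346.

\bibitem{Bax82}
R.~J. Baxter, \emph{Magnetisation discontinuity of the two-dimensional Potts
model}, J. Phys. A, 15 (1982), 3329--3340.

\bibitem{BD12}
V.~Beffara and H.~Duminil-Copin, \emph{The self-dual point of the
two-dimensional random-cluster model is critical for $q\ge1$}, Probab. Theory
Related Fields, 153 (2012), 511--542.

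\bibitem{BDS15}
V.~Beffara, H.~Duminil-Copin and S.~Smirnov, \emph{On the critical parameters
of the $q\ge4$ random-cluster model on isoradial graphs}, arXiv:1507.01356,
2015.

\bibitem{BdT11}
C.~Boutillier and B.~de Tili\`ere, \emph{The critical $Z$-invariant Ising model
via dimers: locality property}, Comm. Math. Phys., 301 (2011), 473--516.

\bibitem{CS12}
D.~Chelkak and S.~Smirnov, \emph{Universality in the 2D Ising model and
conformal invariance of fermionic observables}, Invent. Math., 189 (2012),
515--580.

\bibitem{DA26}
L.~D'Alimonte, \emph{Baxter's formulas for planar critical FK-percolation with
$q>4$ and the isotropic antiferroelectric 6-vertex model}, arXiv:2612.13690,
2026.

\bibitem{dT07}
B.~de Tili\`ere, \emph{Quadri-tilings of the plane}, Probab. Theory Related
Fields, 137 (2007), 487--518.

\bibitem{DGHMT21}
H.~Duminil-Copin, M.~Gagnebin, M.~Harel, I.~Manolescu and V.~Tassion,
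\emph{Discontinuity of the phase transition for the planar random-cluster and
Potts models with $q>4$}, Ann. Sci. \'Ec. Norm. Sup\'er., 54 (2021),
1363--1413.

\bibitem{DLM18}
H.~Duminil-Copin, J.-H. Li and I.~Manolescu, \emph{Universality for the
random-cluster model on isoradial graphs}, Electron. J. Probab., 23 (2018),
no.~96.

\bibitem{DRT19}
H.~Duminil-Copin, A.~Raoufi and V.~Tassion, \emph{Sharp phase transition for
the random-cluster and Potts models via decision trees}, Ann. of Math., 189
(2019), 75--99.

\bibitem{DST17}
H.~Duminil-Copin, V.~Sidoravicius and V.~Tassion, \emph{Continuity of the phase
transition for planar random-cluster and Potts models with $1\le q\le4$}, Comm.
Math. Phys., 349 (2017), 47--107.

\bibitem{GlM20}
A.~Glazman and I.~Manolescu, \emph{Self-avoiding walk on $\bbZ^2$ with
Yang--Baxter weights: universality of critical fugacity and 2-point function},
Ann. Inst. Henri Poincar\'e Probab. Stat., 56 (2020), 2281--2300.

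\bibitem{Gri06}
G.~R. Grimmett, \emph{The random-cluster model}, Springer, Berlin, 2006.

\bibitem{GM14}
G.~R. Grimmett and I.~Manolescu, \emph{Bond percolation on isoradial graphs:
criticality and universality}, Probab. Theory Related Fields, 159 (2014),
273--327.

\bibitem{HM26}
U.~T. Hansen and I.~Manolescu, \emph{Universality of large-scale geometry for
critical random-cluster models}, arXiv:2611.00425, 2026.

\bibitem{Ken02}
R.~Kenyon, \emph{The Laplacian and Dirac operators on critical planar graphs},
Invent. Math., 150 (2002), 409--439.

\bibitem{Ken04}
R.~Kenyon, \emph{An introduction to the dimer model}, ICTP Lecture Notes XVII,
2004.

\bibitem{Mah23}
R.~Mahfouf, \emph{Crossing estimates for the Ising model on general
s-embeddings}, arXiv:2309.08470, 2023.

\end{thebibliography}

\end{document}
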